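\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\EL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\out}{out}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Err}{\mathrm{Err}}

\title{An asymptotically optimal coloring bound for intersections of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

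\begin{document}

\begin{abstract}
If each of $k$ matroids on a set $V$ has chromatic number at most $\Delta$, then $k(\Delta-1)+1$ colors are known to suffice for their intersection. Aharoni, Berger, Guo and Kotlar conjectured that $(k-1)\Delta+1$ colors suffice. We prove this asymptotically: for every $k\ge2$ the chromatic number of the intersection is at most $(k-1+o(1))\Delta$, with an error term independent of $|V|$. The factor $k-1$ is best possible when $k-1$ is a prime power. For the list chromatic number we obtain the same factor, with an additive term logarithmic in $|V|$. The proof combines local ratio rounding with Brouwer's fixed point theorem.
\end{abstract}
\maketitle

\section{Preliminaries}

\subsection{Complexes and colorings}
A \emph{complex} $\C$ on a finite set $V$ is a non-empty family of subsets of $V$ that is closed under taking subsets. Its \emph{chromatic number} $\chi(\C)$ is the least number of its members that cover $V$. Given lists $(L_v)_{v\in V}$, a \emph{list coloring} picks a color from each list so that every color class belongs to $\C$. The \emph{list chromatic number} $\chi_\ell(\C)$ is the least list size that guarantees a list coloring.

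We write $f[S]=\sum_{v\in S}f(v)$ and $t^+=\max(t,0)$. A coordinate of a vector is \emph{fractional} if it is not an integer.

\subsection{Matroids}
A matroid is identified with its complex of independent sets. The matroids in our statements are loopless, and $k\ge2$ throughout. Let $\EL=\{\M_1,\dots,\M_k\}$ be matroids on $V$, with rank functions $r_1,\dots,r_k$. A set $U\subseteq V$ is \emph{$D$-sparse} if $|S|\le Dr_i(S)$ for all $S\subseteq U$ and all $i$. For an integer $D$, Edmonds' covering theorem says that this holds exactly when each $\M_i$, restricted to $U$, has chromatic number at most $D$. For this and the other standard facts below, see \cite{Schrijver}.

The \emph{greedy base} of an ordering of $V$ consists of the elements not spanned by their predecessors. Moving one element in the ordering changes the greedy base in at most two elements. If $V$ is ordered by decreasing weights $z\in\Z_{\ge0}^V$, then the greedy base has maximum weight, and
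\begin{equation}\label{eq:levels}
\max_{I\in\M_i}z[I]=\sum_{j\ge0}r_i(\{v\mid z(v)>j\}).
\end{equation}

\subsection{Polytopes}
Let $P(\C)$ be the convex hull of the vectors $\one_S$, $S\in\C$. For a matroid with rank function $r$, this polytope is defined by $x\ge0$ and $x[S]\le r(S)$. The sets that are \emph{tight} for $x$, meaning $x[S]=r(S)$, form a lattice under union and intersection. In a lattice of sets containing $\emptyset$, every member is a union of differences of consecutive sets of any fixed maximal chain. As in \cite{ABGK}, put
\[
R(\EL)=\bigcap_{i=1}^kP(\M_i),\qquad \bar\nu^*_w(\EL)=\max_{x\in R(\EL)}w\cdot x .
\]

\begin{observation}\label{ob:threshold}
If $p\in P(\C)$, then $\{v\mid p(v)>1-1/|V|\}\in\C$.
\end{observation}
\begin{proof}
By the union bound, a random member of $\C$ with marginals $p$ contains this set with positive probability.
\end{proof}

We shall repeatedly use that, for $\theta$ uniform in an interval, the distribution of $\{v\mid p(v)>\theta\}$ is continuous in $p$.

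\section{Preview}
Let $\Delta=\max_i\chi(\M_i)$. Aharoni, Berger, Guo and Kotlar \cite[Corollary 7.2]{ABGK} proved that
\begin{equation}\label{eq:old}
\chi_\ell\Big(\bigcap\EL\Big)\le(2k-1)\Delta .
\end{equation}
Aharoni, Berger, Jo\'o, Kotlar and Ziv \cite{ABJKZ} recently bounded the chromatic number by $1+\sum_i(\chi(\M_i)-1)\le k(\Delta-1)+1$; see also \cite{AGS}. B\'erczi, Chandrasekaran, Chekuri, Liu and Ravi \cite{BCCLR} extended this to lists. The expected factor is smaller.

\begin{conjecture}[{\cite[Conjecture 7.5]{ABGK}}]\label{conj}
$\chi(\bigcap\EL)\le(k-1)\Delta+1$.
\end{conjecture}

The case $k=2$ goes back to Aharoni and Berger \cite{AB}. Our main result is the asymptotic form of the conjecture, for every $k$ and arbitrary matroids.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $\eps>0$ there is $C=C(k,\eps)$ such that any $k$ matroids on a common ground set satisfy
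\[
\chi\Big(\bigcap_{i=1}^k\M_i\Big)\le(k-1+\eps)\max_{1\le i\le k}\chi(\M_i)+C.
\]
\end{theorem}

\begin{example}[sharpness]
The following construction is standard. Let $k-1$ be a prime power. From a projective plane of order $k-1$ delete a point and the lines through it, and repeat each remaining line $j$ times. The resulting $k$-partite hypergraph is regular of degree $\Delta=(k-1)j$, and its $(k-1)\Delta$ edges intersect pairwise. The stars of each side define a partition matroid on the edges. These $k$ matroids have chromatic number $\Delta$, and their intersection has chromatic number $(k-1)\Delta$.
\end{example}

We derive Theorem~\ref{thm:main} from a statement about lists.

\begin{theorem}\label{thm:lists}
For every $k\ge2$ and $\eps>0$ there are integers $q$ and $\Delta_0$ with the following property. Let $\Delta\ge\Delta_0$ and $\chi(\M_i)\le\Delta$ for all $i$. Suppose that the colors are divided into $q$ groups, and that each list has at least $(k-1+\eps)\Delta/q$ colors in each group. Then $\bigcap\EL$ has a list coloring.
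\end{theorem}

\begin{corollary}\label{cor:lists}
For some $C=C(k,\eps)$,
\[
\chi_\ell\Big(\bigcap\EL\Big)\le(k-1+\eps)\max_i\chi(\M_i)+C\log(2|V|).
\]
\end{corollary}

We do not prove the exact form of Conjecture~\ref{conj}, and we do not know whether the logarithm in Corollary~\ref{cor:lists} can be removed in general.

The closest earlier results with a factor below $k$ concern special cases or relaxations. For two matroids, Arndt, Moseley, Pruhs, Swamy and Zlatin \cite{AMPSZ} obtained $(1+\eps)\Delta$ colors when $\Delta$ is at least a large multiple of $\log|V|$. For partition matroids, the proof of the Alon--Kim conjecture \cite{AK} by Qiao, Lu and Song \cite{QLS} gives $(k-1+1/k+o(1))\Delta$. For the fractional chromatic number, the factor $k-1$ is due to F\"uredi, Kahn and Seymour \cite{FKS} for partition matroids, and to Linhares, Olver, Swamy and Zenklusen \cite{LOSZ} for $k=3$. Cong and Zhao \cite{CZ} obtained the fractional factor $k-1+1/k$ in general.

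The proof colors the elements in stages. A stage that spends $s$ colors should lower the sparsity parameter of the uncolored set by about $s/(k-1)$, so it has to make progress in all dense flats at once. Section~\ref{sec:prices} gives a rounding procedure that serves a single weight function, and whose output is stable under small changes of its input. In Section~\ref{sec:families} we use this stability, through the tool of Section~\ref{sec:tool}, to serve a low-dimensional family of weight functions continuously. In Section~\ref{sec:density} the weights come from chains of dense flats, and a fixed point serves all the flats together.

\section{A topological tool}\label{sec:tool}
Call a map \emph{admissible} if it is continuous and semialgebraic. We use only the basic closure properties and dimension theory of semialgebraic sets \cite{BCR}.

Let $\mathcal B\subseteq\R^N$ be a box with integer vertices. A function $f$ on its integer points extends to $\mathcal B$ as follows: $f(\xi)$ is the expected value of $f$ when each $\xi_j$ is independently rounded up or down, with mean $\xi_j$. The extension is continuous, and multilinear on each unit cube. If $f$ is $C$-Lipschitz in the $\ell_1$ norm, then so is the extension.

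The next lemma carries out most of this rounding continuously in a parameter. The idea of small second-order steps orthogonal to the gradient is borrowed from Subag \cite{Subag}.

\begin{lemma}\label{lem:tool}
For $C\ge1$ and $0<\eta<1$ there is $K=K(C,\eta)$ with the following property. Let $d,m\ge1$ be integers, and let $\Theta$ be a compact semialgebraic set of dimension at most $d$. Let $f(w,z)$ be admissible in $w\in\Theta$ and $C$-Lipschitz in $z\in\mathcal B\cap\Z^N$. Let $\xi:\Theta\to\mathcal B$ be admissible, with at most $m$ fractional coordinates at each point, and put $b=\eta m+Kd$.

Then there is an admissible $\zeta:\Theta\to\mathcal B$ such that, for every $w$, the vector $\zeta(w)$ has at most $b$ fractional coordinates and $f(w,\zeta(w))\ge f(w,\xi(w))-b$.
\end{lemma}

\begin{proof}
Put $\delta=\eta/(5C)$ and $\sigma_0=\delta m+C^2d/\delta^3$. For $\xi\in\mathcal B$ let
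\[
g_j=(\xi_j-\lfloor\xi_j\rfloor)(\lceil\xi_j\rceil-\xi_j),\qquad \sigma=\sum_jg_j,\qquad G=\operatorname{diag}(g_j).
\]
Let $H$ be the Hessian of $f(w,\cdot)$ in the fractional coordinates. Its diagonal is zero, and the Hessian of $f-\delta\sigma$ is $H+2\delta I$. Set
\[
A=G(H+2\delta I)G,\qquad \alpha=G\nabla f,\qquad\beta=G\nabla\sigma ,
\]
with zero entries at integer coordinates. All three are admissible in $(w,\xi)$, since the derivatives are bounded and $g_j$ vanishes at the integers.

We first count the positive eigenvalues of $A$. The discrete derivative of $f$ in coordinate $i$ is bounded by $C$. Its covariance with the rounding of $\xi_j$, normalized to variance $1$, is $\sqrt{g_j}H_{ij}$. So Bessel's inequality gives $\sum_jg_jH_{ij}^2\le C^2$. With $\Sigma=\sum_jg_j^2$, it follows that $\operatorname{tr}A=2\delta\Sigma$ and $\operatorname{tr}A^2\le C^2\Sigma$. If $\xi$ has at most $m$ fractional coordinates and $\sigma\ge\sigma_0$, then by Cauchy--Schwarz the number of positive eigenvalues is at least
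\[
\frac{(\operatorname{tr}A)^2}{\operatorname{tr}A^2}\ge\frac{4\delta^2\sigma^2}{C^2m}\ge16d\ge d+3 .
\]
By compactness there is $c>0$ such that at all these points $A$ has $d+3$ eigenvalues greater than $c$. The constants $c,c'$ and those implicit in $O(\cdot)$ may depend on $f,\mathcal B,\Theta,m,d,\delta$, but not on the step size $t$ or the step.

Fix a small $t>0$. We describe one step, applied to the current map $\xi$. On the set of $w$ with $\sigma\ge\sigma_0$, let $B(w)$ be the positive part of the symmetric matrix
\[
A-t^{-4}(\alpha\alpha^{\mathsf T}+\beta\beta^{\mathsf T})-cI .
\]
It is admissible and has rank at least $d+1$. Hence $\{(w,u)\mid B(w)u=0\}$ has dimension less than $N$, and some $u\in\R^N$ satisfies $B(w)u\ne0$ for all these $w$. The admissible unit vector $v=Bu/\|Bu\|_2$ satisfies
\[
v^{\mathsf T}Av\ge c+t^{-4}\big((\alpha\cdot v)^2+(\beta\cdot v)^2\big).
\]
Thus $\alpha\cdot v$ and $\beta\cdot v$ are $O(t^2)$, and $\|Gv\|_2^2\ge c'>0$. Replace $\xi$ by $\xi+t\kappa Gv$, where $\kappa=\min(1,(\sigma-\sigma_0)^+)$. The new map is admissible on $\Theta$. Integer coordinates stay fixed, and the others stay in their open unit intervals. By Taylor's formula, $f-\delta\sigma$ drops by at most $O(t^3)$, and $\sigma$ drops by at least $c't^2\kappa^2-O(t^3)$.

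Perform $\lceil m/(c't^2)\rceil$ steps. Initially $\sigma\le m/4$. So, for small $t$, each $w$ has $\sigma\le\sigma_0+1$ at some time, and therefore $\sigma\le\sigma_0+2$ at the end. The total drop of $f$ is at most $\delta m/4+1$.

Finally, apply to each coordinate the continuous map that sends $[j-\frac13,j+\frac13]$ to $j$ for every $j\in\Z$, and is linear in between. This moves $\xi$ by at most $2\sigma$ in $\ell_1$ and leaves at most $9\sigma/2$ fractional coordinates. The resulting map is the required $\zeta$.
\end{proof}

\section{Rounding by prices}\label{sec:prices}
Let $\N_1,\dots,\N_k$ be matroids on a linearly ordered set $E$. The procedure below is of local ratio type. Its forward pass is a batched version, with initial prices, of that of Garg, Jordan and Svensson \cite{GJS}.

\subsection{The procedure}
Fix a positive integer $T$ and a power of two $W\ge2$. An \emph{input} is an integer vector that assigns to each $e\in E$:
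\begin{itemize}
\item a weight $a(e)\in\{0,\dots,W\}$;
\item initial prices $y_1(e),\dots,y_k(e)\in\Z_{\ge0}$;
\item a layer $l(e)\in\{1,\dots,2T+2\}$;
\item $3\log_2W$ bits, encoding a \emph{slot} in $\{1,\dots,W^2\}$ and a number in $\{1,\dots,W\}$. If the latter is $1$, then $e$ is \emph{marked}.
\end{itemize}
An element is \emph{active} if $l(e)\le2T$, and its \emph{round} $t(e)$ is then $(l(e)-1)W^2$ plus its slot. There are $N=2TW^2$ rounds. Let $A$ be the set of active elements and $A_t$ the set of those in round $t$. The sets $A_{>t}$ and $A_{\ge t}$ are defined accordingly.

For a \emph{price vector} $u\in\{0,\dots,W\}^E$ let
\[
\phi_i(u)=\max_{I\in\N_i}(y_i+u)[I],
\]
and let $G_i(u)$ be the greedy base attaining this maximum, with ties broken by the order of $E$. Let $\tau_i(e,u)$ be the number of integers $j\in[y_i(e),y_i(e)+W)$ for which $e$ is spanned in $\N_i$ by $\{f\ne e\mid y_i(f)+u(f)>j\}$. These $j$ form an initial segment of the interval, and $\tau_i(e,u)$ is non-decreasing in $u$. By \eqref{eq:levels}, if $u(e)=0$ and $p\in\{0,\dots,W\}$, then
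\begin{equation}\label{eq:raise}
\phi_i(u+p\one_{\{e\}})=\phi_i(u)+(p-\tau_i(e,u))^+ .
\end{equation}

\emph{Forward pass.} Start with $u_i^0=0$. For $t=1,\dots,N$ and $e\in A_t$, put $c_i(e)=W$ if $e$ is marked, and otherwise put
\[
c_i(e)=\tau_i\big(e,\;u_i^{t-1}+W\one_{\{f\in A_t\mid f<e\}}\big).
\]
Let $\rho(e)=(a(e)-\sum_ic_i(e))^+$ and $u_i^t(e)=c_i(e)+\rho(e)$, which is at most $W$. Outside $A_t$ let $u^t_i=u_i^{t-1}$.

\emph{Backward pass.} Start with $I_N=\emptyset$. For $t=N,\dots,1$, obtain $I_{t-1}$ by adding to $I_t$ those $e\in A_t$ that have $\rho(e)>0$ and lie in $G_i(u_i^t+W\one_{I_t})$ for all $i$. The \emph{output} is the common independent set
\[
\out=I_0\cap\bigcap_{i=1}^kG_i(W\one_{I_0}).
\]

\begin{lemma}\label{lem:stable}
Changing one coordinate of the input by $1$ changes the output in at most $C=C(k,T,W)$ elements.
\end{lemma}
\begin{proof}
Fix $i$ and $t$. For each integer $j$, order $E$ in three groups, each in the order of $E$: first the elements with $y_i+u_i^{t-1}>j$, then the elements of $A_t$ with $y_i\le j<y_i+W$, and then the rest. For unmarked $e\in A_t$, the number $c_i(e)$ counts the $j$ for which $e$ is in the second group and outside the greedy base.

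Suppose that a single element changes its value of $u_i^{t-1}$, its membership in $A_t$, and its initial price, the last by at most $1$. It changes group for at most $W+1$ values of $j$, so $c_i$ changes at no more than $2(W+1)$ other elements. Hence each forward round multiplies the number of affected elements by a factor bounded in terms of $k$ and $W$. The same holds for the backward rounds and the final intersection, since a change at one element alters $G_i$ in at most two elements.
\end{proof}

\subsection{The weight of the output}
For $e\in A_t$ put
\[
\err_i(e)=c_i(e)-\tau_i(e,u_i^{t-1})\ge0,\qquad \Err=\sum_i\err_i[A].
\]
By \eqref{eq:raise}, at any price vector that is at least $u_i^{t-1}$, raising the price of $e$ from $0$ to $u_i^t(e)$ increases $\phi_i$ by at most $\rho(e)+\err_i(e)$. If we pass from $u_i^{t-1}$ to $u_i^t$ in the order of $E$, then the increase at $e$ is at least $\rho(e)$. Thus
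\begin{equation}\label{eq:round}
\rho[A_t]\le\phi_i(u_i^t)-\phi_i(u_i^{t-1})\le(\rho+\err_i)[A_t].
\end{equation}
For $I\subseteq A_{>t}$ define
\[
H_i^t(I)=\phi_i(u_i^t+W\one_I)-\phi_i(u_i^t)-W|I|.
\]

\begin{lemma}\label{lem:output}
$a[\out]\ge\rho[A]-\Err$.
\end{lemma}
\begin{proof}
Fix $t$. Put $S_i=A_t\cap G_i(u_i^t+W\one_{I_t})$ and $X=I_{t-1}\setminus I_t\subseteq S_i$. We pass from $u_i^t+W\one_{I_t}$ to $u_i^{t-1}+W\one_{I_{t-1}}$ in three steps. Lowering the prices on $A_t\setminus S_i$ to $0$ leaves $\phi_i$ unchanged. Raising those on $X$ to $W$ gains $W|X|-(c_i+\rho)[X]$. Lowering those on $S_i\setminus X$ to $0$ loses at most $(\rho+\err_i)[S_i\setminus X]$. With the lower bound in \eqref{eq:round}, this gives
\[
H_i^{t-1}(I_{t-1})-H_i^t(I_t)\ge\rho[A_t\setminus S_i]-c_i[X]-\err_i[A_t].
\]
Now $a[X]-\sum_ic_i[X]=\rho[X]$, and every $e\in A_t\setminus X$ with $\rho(e)>0$ lies outside some $S_i$. Summing over $i$ and $t$ yields
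\[
a[I_0]+\sum_iH_i^0(I_0)\ge\rho[A]-\Err .
\]
Since $H_i^0(I_0)\le-W|I_0\setminus G_i(W\one_{I_0})|$ and $a\le W$, the left side is at most $a[\out]$.
\end{proof}

Suppose that for each $i$ the set $E$ is partitioned into \emph{$i$-blocks}, and let $B_i(e)$ be the $i$-block of $e$. Given $x\in[0,1]^E$, define
\[
\load(e,S)=x(e)+\sum_{i=1}^k\min\big(1-x(e),\;x[B_i(e)\cap S\setminus\{e\}]\big).
\]
This is non-decreasing in $S$ and at most $k$. Call $\phi_i$ \emph{separable} if it is a sum, over the $i$-blocks, of functions of the prices in one block.

\begin{lemma}\label{lem:fractional}
If every $\phi_i$ is separable and $x\in\bigcap_iP(\N_i)$, then
\[
\sum_{e\in A}a(e)x(e)\le\sum_{e\in A}\rho(e)\load(e,A_{\ge t(e)})+\Err+\sum_i\big(\phi_i(0)-y_i\cdot x\big).
\]
\end{lemma}
\begin{proof}
Fix $i$ and $J\in\N_i$, and put $J_t=J\cap A_{>t}$. The difference $H_i^t(J_t)-H_i^{t-1}(J_{t-1})$ is a sum over the $i$-blocks $B$. A block disjoint from $J_{t-1}$ contributes $0$. Any other block contributes at least
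\[
(c_i+\rho)[J\cap A_t\cap B]-(\rho+\err_i)[A_t\cap B].
\]
Indeed, in passing from $u_i^{t-1}+W\one_{J_{t-1}}$ to $u_i^t+W\one_{J_t}$ only the prices on $J\cap A_t$ fall, each by $W-c_i-\rho$, and the upper bound in \eqref{eq:round} holds block by block.

Let $Y$ be the set of $e\in A\setminus J$ for which $B_i(e)$ meets $J\cap A_{\ge t(e)}$. Summing over $t$,
\[
c_i[J\cap A]-\rho[Y]-\err_i[A]\le-H_i^0(J_0)\le\phi_i(0)-y_i[J].
\]
Now take $J$ at random with marginals $x$. The probability that $e\in Y$ is at most the $i$th minimum in $\load(e,A_{\ge t(e)})$. Take expectations, sum over $i$, and use $a\le\rho+\sum_ic_i$.
\end{proof}

The purpose of the marks is to make the error small.

\begin{lemma}\label{lem:error}
Fix the weights, initial prices and layers, and let the bits of the active elements be independent and uniform. Then $\E\,\Err\le3k|A|$.
\end{lemma}
\begin{proof}
Fix $i$ and $e\in A$. Run the forward pass with $e$ made inactive, obtaining sets $\hat A_t$ and prices $\hat u_i^t$. The numbers $\theta_t=\E\,\tau_i(e,\hat u_i^t)$ are non-decreasing and lie in $[0,W]$. Given that $e$ is unmarked and in round $t$, we have $u_i^{t-1}=\hat u_i^{t-1}$, so the expectation of $\err_i(e)$ is at most
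\begin{equation}\label{eq:err}
\E\,\tau_i(e,\hat u_i^{t-1}+W\one_{\hat A_t})-\theta_{t-1}.
\end{equation}
Suppose that rounds $t,\dots,t+W-1$ all belong to the layer of $e$. Conditioned on the members and marks of the rounds before $t$, the set of marked elements of these $W$ rounds has the same distribution as $\hat A_t$. Marked elements receive price $W$, so \eqref{eq:err} is at most $\theta_{t+W-1}-\theta_{t-1}$.

These differences sum to at most $W^2$ over the layer. For each of the last $W-1$ rounds of the layer, \eqref{eq:err} is at most $W$. Averaging over the $W^2$ slots gives at most $2$. The event that $e$ is marked adds at most $1$.
\end{proof}

\section{Continuous families of common independent sets}\label{sec:families}

\subsection{A bound}
\begin{theorem}\label{thm:family}
For $k\ge2$ and $0<\eta<1$ there is $K=K(k,\eta)$ with the following property. Let $n,d\ge1$ be integers, and let $\EL=\{\N_1,\dots,\N_k\}$ be matroids on $E$, where $\N_1$ has rank at most $n$. Let $\Theta\subseteq[0,1]^E$ be compact and semialgebraic, of dimension at most $d$.

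Then there is a continuous map $w\mapsto p_w$ from $\Theta$ to $[0,1]^E$ such that, for every $w$, we have $\supp p_w\in\bigcap\EL$ and
\[
w[\{e\mid p_w(e)=1\}]\ge\frac{\bar\nu^*_w(\EL)}{k-1}-\eta n-Kd .
\]
\end{theorem}

For the proof, put $m=kn+d$ and $\delta=\eta/(11k)$, and let $W$ be the least power of two that is at least $10k/\delta$. In this section $r_i$ is the rank function of $\N_i$, and $K$ stands for various constants that depend only on $k$ and $\eta$. We build a fractional input for the procedure of Section~\ref{sec:prices}, varying admissibly with $w$.

\subsection{A fractional solution and initial prices}
\begin{lemma}\label{lem:face}
There is an admissible map $w\mapsto x=x_w\in R(\EL)$ such that $w\cdot x\ge\bar\nu^*_w(\EL)-1$, the point $x$ lies in a face of dimension at most $d$, and $|\supp x|\le m$.
\end{lemma}
\begin{proof}
The normal cones of the faces of dimension greater than $d$ have dimension less than $|E|-d$. So there is an arbitrarily small vector $g$ for which $\Theta+g$ misses all of them, and hence has positive distance from them. Let $x$ be the point of $R(\EL)$ nearest to $(w+g)/t$, for a small $t>0$. Then $w+g-tx$ is in the normal cone of the smallest face containing $x$, so this face has dimension at most $d$. Since $x$ maximizes $(w+g)\cdot x-\frac t2\|x\|_2^2$, the bound on $w\cdot x$ holds when $g$ and $t$ are small.

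Take a maximal chain of tight sets in each $\N_i$. Its differences have integer $x$-sums and $x[E]\le n$, so at most $n$ of them meet $\supp x$. A vector on $\supp x$ with sum $0$ on all these differences is parallel to the smallest face containing $x$. Hence $|\supp x|-kn\le d$.
\end{proof}

Put $\Lambda=2(W+1)|E|+2$ and $\eps_0=(2^{|E|}\Lambda(|E|+2))^{-1}$. Let $\psi$ equal $\Lambda$ on $[0,\eps_0]$, vanish on $[2\eps_0,\infty)$, and be linear in between. Define
\[
\bar y_i(e)=\min\Big(1,\frac{x(e)}{\eps_0}\Big)\sum_{S\ni e}\psi\big(r_i(S)-x[S]\big).
\]
This is admissible in $w$ and vanishes outside $\supp x$. Let $\mathcal T_i$ be the family of sets $S$ with $r_i(S)-x[S]<\eps_0$. Two elements are put in the same $i$-block if no member of $\mathcal T_i$ separates them. The blocks have two properties that we shall need.
\begin{enumerate}[(B1)]
\item The vectors on $\supp x$ with sum $0$ on every block form a space of dimension at most $d$. Indeed, they have sum $0$ on all tight sets.
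\item The blocks at any point close enough to $w$ refine those at $w$. So, for fixed $e$ and $S$, a strict upper bound on $\load(e,S)$ is an open condition on $w$.
\end{enumerate}

\begin{lemma}\label{lem:separable}
If $y_i$ is obtained by rounding each coordinate of $\bar y_i$ up or down, then $\phi_i$ is separable and $\phi_i(0)-y_i\cdot x\le2m+1$.
\end{lemma}
\begin{proof}
Write $\psi_S=\psi(r_i(S)-x[S])$ and $Y=\sum_S\psi_Sr_i(S)$. The choice of $\eps_0$ gives $\bar y_i\cdot x\ge Y-1$. On the other hand, every $I\in\N_i$ satisfies
\[
\bar y_i[I]\le Y-\sum_S\psi_S\big(r_i(S)-|I\cap S|\big)\le Y.
\]
The second assertion follows, since $\|y_i-\bar y_i\|_1\le m$.

Let $\mathcal I$ be the family of $I\in\N_i$ with $|I\cap S|=r_i(S)$ for all $S\in\mathcal T_i$. Some independent set has $\bar y_i$-weight at least $Y-1$, while those outside $\mathcal I$ have weight at most $Y-\Lambda$. By the choice of $\Lambda$, the maximum defining $\phi_i(u)$ is attained in $\mathcal I$ for every price vector $u$.

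Take a maximal chain $\emptyset=S_0\subset\dots\subset S_h$ in the lattice generated by $\mathcal T_i$. The $i$-blocks are its differences and, if non-empty, $E\setminus S_h$. The numbers $|I\cap S_j|$ determine $|I\cap S|$ for all $S$ in the lattice. As $\mathcal I\ne\emptyset$, it follows that $\mathcal I$ consists of the independent sets with $|I\cap S_j|=r_i(S_j)$ for all $j$. Such a set is formed by choosing, separately, a base of each $(\N_i|S_j)/S_{j-1}$ and an independent set of $\N_i/S_h$. So $\phi_i$ is separable.
\end{proof}

\subsection{Layers}
Chan and Lau \cite{CL} order the support of an extreme fractional matching by repeatedly removing a heaviest edge at a vertex of degree less than $k$. We need such an order with boundedly many layers. To get it, we exempt a small set $Z$ from the load condition.

\begin{lemma}\label{lem:peel}
There is $T=T(k,\eta)$ with the following property. For each $w$ there is a $K$-Lipschitz function $b\ge0$ on the subsets $Z$ of $\supp x$ such that:
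\begin{enumerate}[(i)]
\item if $Z$ contains each element independently with probability $\delta$, then $\E\,b(Z)\le2\delta m+Kd$;
\item for each $Z$ there is $\ell:\supp x\to\{1,\dots,T+1\}$, taking the value $T+1$ at most $b(Z)$ times, such that $\load(e,\{f\mid\ell(f)\ge\ell(e)\})\le k-1$ whenever $e\notin Z$ and $\ell(e)\le T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ be the least integer with $(1-\delta)^h\le\delta$, and put $\gamma=\delta/(hk(k+1))$. We remove elements from $\supp x$ in steps. The value $\ell(e)$ is the step at which $e$ is removed, or $T+1$ if it remains.

The size of a block means the number of its remaining elements, and blocks of different partitions are counted separately. A block is \emph{small} if its size is between $1$ and $k-1$, and \emph{large} if its size exceeds $k$. A \emph{peeling step} removes from each small block an element of maximum $x$-value. The load of such an element $e$ is at most $(k-1)x(e)+(k-1)(1-x(e))=k-1$.

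Peel as long as there are at least $\gamma m$ small blocks. This takes at most $k/\gamma$ steps. Let $U$ be the remaining set. By (B1), at least $|U|-d$ blocks meet $U$. Their sizes sum to $k|U|$, so the sizes of the large blocks exceed $k$ by at most $k(d+\gamma m)$ in total. Hence at most $k(k+1)(d+\gamma m)$ elements lie in large blocks.

Join two elements of $U$ if they share a block that is not large. This graph has degrees less than $k^2$. Call an element of $U$ a \emph{source} if it lies in $Z$ or in a small block. Let $b(Z)$ be the number of elements of $U$ at distance more than $h$ from all sources. The degree bound shows that $b$ is $K$-Lipschitz.

Remove $Z\cap U$ in one step, and then peel $(k-1)(h+1)$ more times. A small block is emptied within $k-1$ steps, and a block of size $k$ is small or empty once it loses an element. So everything within distance $h$ of a source is removed. This proves (ii).

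An element of a component with more than $h$ vertices is counted by $b(Z)$ with probability at most $\delta$. Next consider a component that meets no small or large block. It is a union of blocks of size $k$ in each partition, so it has as many blocks as elements. Its block equations are dependent, because the equations of each partition have the same sum. So it supports a non-zero vector as in (B1), and there are at most $d$ such components. Therefore the components with at most $h$ vertices contribute at most $h(d+k(k+1)(d+\gamma m))\le\delta m+Kd$ to $b(Z)$. This proves (i).
\end{proof}

\begin{lemma}\label{lem:layers}
There are an admissible map $w\mapsto\ell=\ell_w\in[1,T+1]^E$ and sets $Z_w\subseteq E$ such that, for every $w$:
\begin{enumerate}[(a)]
\item if $\ell(e)<T+1$, then $x(e)>0$, and either $e\in Z_w$ or
\[
\load(e,\{f\mid\ell(f)>\ell(e)-1\})<k-1+\delta;
\]
\item both $|Z_w|$ and $x[\{e\mid\ell(e)>T\}]$ are less than $4\delta m+Kd$.
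\end{enumerate}
\end{lemma}
\begin{proof}
We first choose $Z_w$. By (B2) and compactness, there are finitely many points $w_j$, with neighborhoods $O_j$ covering $\Theta$, such that the following hold on $O_j$. Here $E_j=\supp x_{w_j}$.
\begin{itemize}
\item $x>x_{w_j}/2$ on $E_j$, and $x[E\setminus E_j]<1$.
\item Every inequality $\load(e,S)<k-1+\delta$ that is valid at $w_j$ remains valid.
\end{itemize}
Let $b_j$ be given by Lemma~\ref{lem:peel} at $w_j$, and let $(\lambda_j)$ be an admissible partition of unity subordinate to $(O_j)$. Put
\[
f(w,\one_Z)=-|Z|-\sum_j\lambda_j(w)\,b_j(Z\cap E_j),\qquad \xi(w)=\delta\min(1,x_w/\eps_1),
\]
where $\eps_1>0$ is so small that $\xi(w)=\delta$ on $E_j$ whenever $w\in O_j$. Then $f(w,\xi(w))\ge-3\delta m-Kd$.

Apply Lemma~\ref{lem:tool}, with its parameter $\eta$ small in terms of $\delta$ and the Lipschitz constant of $f$, and let $Z_w=\supp\zeta(w)$. Rounding up the fractional coordinates of $\zeta(w)$ gives $f(w,\one_{Z_w})\ge-4\delta m-Kd$. So for each $w$ there is $j$ with $w\in O_j$ and
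\[
|Z_w|+b_j(Z_w\cap E_j)\le4\delta m+Kd.
\]
The corresponding function from Lemma~\ref{lem:peel}(ii), extended by $T+1$ outside $E_j$, satisfies (a) and (b) at $w$. It also satisfies them near $w$, by (B2) and because $e\in Z_w$ is an open condition.

Thus finitely many open sets $O'_j$ cover $\Theta$, each with a function $\ell_j$ that satisfies (a) and (b) on it. Choose admissible $h_j:\Theta\to[0,T]$ with $h_j=T$ outside $O'_j$ and $\min_jh_j=0$ everywhere. Put
\[
\ell(e)=\min_j\big(\ell_j(e)+h_j(w)\big).
\]
An index with $h_j(w)=0$ shows that $\ell\le T+1$ and that (b) holds. If $\ell(e)<T+1$ and $j$ attains the minimum at $e$, then $w\in O'_j$ and $\ell_j(e)<T+1$. Moreover $\ell(f)>\ell(e)-1$ implies $\ell_j(f)>\ell_j(e)-1$. So (a) is inherited from $\ell_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:family}}
Put $\kappa(e)=\min(1,2T+2-2\ell(e))$. Let $\xi(w)$ be the fractional input in which $e$ has weight $Ww(e)\kappa(e)$, initial prices $\bar y_i(e)$, layer $2\ell(e)$, and all bits equal to $\kappa(e)/2$. This map is admissible. Outside $\supp x$ its coordinates are integers, so it has at most $(k+2+3\log_2W)m$ fractional coordinates. For an input $z$ let $f(w,z)=w[\out(z)]$. By Lemma~\ref{lem:stable}, $f$ is $C$-Lipschitz in $z$, with $C$ depending only on $k$ and $\eta$.

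To estimate $f(w,\xi(w))$, fix any rounding of the weights, initial prices and layers. An active element has $2\ell(e)<2T+1$, so it lies in $\supp x$ and has $\kappa(e)=1$. In particular its bits are uniform and $|a(e)-Ww(e)|<1$. An inactive element has $\ell(e)>T$. Also $A_{\ge t(e)}\subseteq\{f\mid\ell(f)>\ell(e)-1\}$ for $e\in A$. Since $\rho\le W$, Lemma~\ref{lem:layers}(a) gives
\[
\sum_{e\in A}\rho(e)\load(e,A_{\ge t(e)})\le(k-1)\rho[A]+W(\delta m+|Z_w|).
\]
Combining this with Lemmas \ref{lem:output}, \ref{lem:fractional} and \ref{lem:separable}, we get
\[
w[\out]\ge\frac{w\cdot x}{k-1}-x[E\setminus A]-\delta m-|Z_w|-\frac{2\,\Err+2m+k(2m+1)}{W}.
\]
By Lemma~\ref{lem:error}, the last fraction has expectation at most $10km/W\le\delta m$. Lemmas \ref{lem:face} and \ref{lem:layers}(b) now yield
\[
f(w,\xi(w))\ge\frac{\bar\nu^*_w(\EL)}{k-1}-10\delta m-Kd.
\]

Apply Lemma~\ref{lem:tool} to obtain $\zeta$ and $b$, with its parameter so small that $(2C+1)b\le\delta m+Kd$. As $\theta$ runs over $[0,1)$, the inputs $\lfloor\zeta(w)+\theta\one\rfloor$ form a monotone sequence of total $\ell_1$ length at most $b$. Let $X_w$ be the intersection of their outputs. Then
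\[
w[X_w]\ge f(w,\lfloor\zeta(w)\rfloor)-Cb\ge f(w,\zeta(w))-2Cb\ge\frac{\bar\nu^*_w(\EL)}{k-1}-11\delta m-Kd,
\]
and $11\delta m\le\eta n+d$.

Let $p'_w(e)$ be the measure of the set of $\theta$ for which $e$ is in the output. The vector $p'_w$ is continuous in $w$, lies in $P(\bigcap\EL)$, and equals $1$ on $X_w$. By Observation~\ref{ob:threshold}, the map $p_w=(1-|E|(1-p'_w))^+$ is as required. \qed

\section{Making the uncolored set sparser}\label{sec:density}

\subsection{One stage of the coloring}
\begin{theorem}\label{thm:stage}
For $k\ge2$ and every integer $L\ge6$ there is $s_0$ with the following property. Let $s\ge s_0$ be an integer, and let $V$ be $D$-sparse, where $D\ge4kL^2s$. Suppose that every list has at least $s$ colors in each of $L$ disjoint groups. Then some subset of $V$ can be list colored from these groups so that the rest is $(D-g)$-sparse, where
\[
g=\frac{(L-5)s}{k-1}.
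\]
\end{theorem}

We begin by giving each element a single candidate color. The next lemma adapts the Beck--Fiala argument \cite{BF} to matroids, by the refinement method of \cite{LOSZ}.

\begin{lemma}\label{lem:split}
If $V$ is $D$-sparse and all lists have size $s$, then a color can be picked from each list so that every color class is $(D/s+2k)$-sparse.
\end{lemma}
\begin{proof}
On $E=\{(v,c)\mid c\in L_v\}$, let $\N_i$ be the direct sum, over the colors $c$, of the restrictions of $\M_i$ to $\{v\mid c\in L_v\}$. Put $\lambda=D/s$. We maintain $z\in[0,1]^E$ with $\sum_cz(v,c)=1$ for all $v$. For each $i$ we also maintain minors of $\N_i$, called \emph{pieces}, whose ground sets partition $E$ and whose direct sum is contained in $\N_i$. A piece is \emph{open} if it has more than $2k$ fractional coordinates. On every open piece $\N$ we keep $z$ in $\lambda P(\N)$. Initially $z\equiv1/s$ and each $\N_i$ is a single piece.

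Suppose that there are $h>0$ fractional coordinates. They involve at most $h/2$ elements $v$, and there are fewer than $h/2$ open pieces. So some non-zero direction on these coordinates preserves the sum at each $v$ and on each open piece. Move in this direction until a coordinate becomes an integer, or some non-empty proper subset $S$ of an open piece $\N$ has $z[S]=\lambda r_{\N}(S)$. In the second case replace $\N$ by $\N|S$ and $\N/S$. The vector $z$ lies in $\lambda$ times the polytope of each. The process ends with $z=\one_Z$ for some $Z$.

Consider a final piece $\N$. At the first moment when it was present and not open, $z$ lay in $\lambda P(\N)$ and was positive on $Z$. At most $2k$ of its coordinates changed afterwards. So every non-empty $S\subseteq Z$ inside this piece has positive rank, and $|S|\le\lambda r_{\N}(S)+2k\le(\lambda+2k)r_{\N}(S)$. Summing over the pieces proves the lemma.
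\end{proof}

\subsection{Proof of Theorem~\ref{thm:stage}}
Use Lemma~\ref{lem:split} to divide $V$ into $(D/L+2k)$-sparse sets $V_1,\dots,V_L$. Use it again to give each element of $V_\pi$ a candidate color from its list in the $\pi$th group, so that the candidates of each color form a $D_1$-sparse set, where $D_1=(D/L+2k)/s+2k$. The assumption on $D$ gives
\begin{equation}\label{eq:numbers}
g\le\frac DL,\qquad \frac DL+2k\le\frac{2D}L,\qquad D_1\le\Big(1+\frac1L\Big)\frac{D}{Ls}.
\end{equation}
Let $\N_i^\pi$ be the direct sum of the restrictions of $\M_i$ to the candidate sets in $V_\pi$. Let $\C$ be the complex of sets $X$ with $X\cap V_\pi\in\N_i^\pi$ for all $i$ and $\pi$. The candidate colors give a list coloring of any member of $\C$. Assume, for a contradiction, that no member of $\C$ has a $(D-g)$-sparse complement.

\medskip\noindent\emph{From colorings to chains of flats.}
For a tuple $F=(F_1,\dots,F_k)$, where $F_i$ is a flat of $\M_i$, put
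\[
r(F)=\sum_ir_i(F_i),\qquad w_F=\sum_i\one_{F_i}.
\]
Let $\cP$ be the set of tuples with $r(F)\ge1$ and $|F_i|\ge(D-g)r_i(F_i)$ for all $i$, ordered by inclusion in each coordinate. Let $\|\cP\|$ be the space of probability measures on $\cP$ whose support is a chain.

For $U\subseteq V$, the function $S\mapsto|U\cap S|-(D-g)r_i(S)$ is supermodular. So it has a largest maximizer $F_i(U)$, which is a flat. Enlarging $U$ adds a non-decreasing function of $S$, so by supermodularity $F_i(U)$ can only grow. The maximum is non-negative and $V$ is $D$-sparse, so
\begin{equation}\label{eq:violated}
|F_i(U)\setminus U|\le g\,r_i(F_i(U)).
\end{equation}
If $V\setminus U\in\C$, then by our assumption $F(U)=(F_i(U))_{i=1}^k$ belongs to $\cP$.

For $p\in P(\C)$ and $0<\theta<1$ put $U_\theta=\{v\mid p(v)\le1-\theta/|V|\}$. These sets are nested, and their complements lie in $\C$ by Observation~\ref{ob:threshold}. Let $\mu_p$ be the distribution of $F(U_\theta)$ for uniform $\theta$. Then $p\mapsto\mu_p$ is a continuous map from $P(\C)$ to $\|\cP\|$. By \eqref{eq:violated},
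\begin{equation}\label{eq:upper}
w_F[\{v\mid p(v)=1\}]\le g\,r(F)\qquad\text{for all }F\in\supp\mu_p .
\end{equation}

\medskip\noindent\emph{From chains of flats to colorings.}
The error in Theorem~\ref{thm:family} is acceptable only for tuples of comparable rank. We therefore cut the chains into windows, at different places for different $\pi$. Put
\[
Q=6k^3L,\qquad \eta=\frac1{3k^2LQ^L},\qquad s_0=\lceil K/\eta\rceil,
\]
where $K=K(k,\eta)$ comes from Theorem~\ref{thm:family}. The \emph{scale} of $F$ is $\lfloor\log_Qr(F)\rfloor$. A \emph{$\pi$-window} is a maximal interval of non-negative integers none of which is congruent to $\pi$ modulo $L$. We identify a window $\Gamma=[j,j']$ with the set of $F\in\cP$ whose scale lies in it, and ignore windows containing no $F$. Put $d_\Gamma=Q^{j'+1}\le Q^{j+L}$.

Fix $\pi$ and a $\pi$-window $\Gamma=[j,j']$. For $\mu\in\|\cP\|$ with $\mu(\Gamma)>0$, let $w\in[0,1]^{V_\pi}$ be the restriction to $V_\pi$ of
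\[
\frac1{k\mu(\Gamma)}\sum_{F\in\Gamma}\mu(F)w_F .
\]
The rank $r(F)$ increases strictly along a chain, so these vectors form a finite union of polytopes of dimension at most $d_\Gamma$. Apply Theorem~\ref{thm:family} to this set and the matroids $\N_i^\pi$, with $\N_1^\pi$ truncated to rank at most $n=sd_\Gamma$. We have $|\supp w|\le(D/L+2k)d_\Gamma\le D_1n$. So $\one_{\supp w}/D_1$ lies in all $k$ matroid polytopes, and $\bar\nu^*_w\ge w[V_\pi]/D_1$. For a small $\eps_2>0$, fixed below, put
\[
p^{\pi,\Gamma}_\mu=\min(1,\mu(\Gamma)/\eps_2)\,p_w,
\]
and put $p^{\pi,\Gamma}_\mu=0$ if $\mu(\Gamma)=0$. This is continuous in $\mu$. Its support is independent in every $\N_i^\pi$ and has at most $sd_\Gamma$ elements.

Next we combine the windows. For $\theta\in[0,1)$ and each $\pi$, write down the sets $\{v\mid p_\mu^{\pi,\Gamma}(v)>\theta\}$ in increasing order of the windows, each in a fixed order of $V$. Discard every entry that is spanned, in some $\N_i^\pi$, by the entries written before it. The surviving entries, over all $\pi$, form a set $X(\mu,\theta)\in\C$. Let $X(\mu)=\bigcap_\theta X(\mu,\theta)$.

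An entry that is discarded for some $\theta$ is also discarded for $\theta=0$. For $\theta=0$, the windows before $\Gamma$ supply at most $2sQ^{j-1}$ entries, because the scale $j-1$ is skipped. The entries of $\Gamma$ are independent, so each matroid discards at most $2sQ^{j-1}$ of them. Hence, if $\mu(\Gamma)\ge\eps_2$, then
\[
w[X(\mu)\cap V_\pi]\ge\frac{w[V_\pi]}{(k-1)D_1}-(\eta s+K)d_\Gamma-2ksQ^{j-1}
\ge\frac{w[V_\pi]}{(k-1)D_1}-\frac{sQ^j}{k^2L}.
\]
Multiplying by $k\mu(\Gamma)$, and using $r(F)\ge Q^j$ for $F\in\Gamma$, we get
\begin{equation}\label{eq:window}
\sum_{F\in\Gamma}\mu(F)\,w_F[X(\mu)\cap V_\pi]\ge\sum_{F\in\Gamma}\mu(F)\Big(\frac{w_F[V_\pi]}{(k-1)D_1}-\frac{s\,r(F)}{kL}\Big).
\end{equation}
If $\mu(\Gamma)<\eps_2$, then \eqref{eq:window} holds up to an additive error $k|V|\eps_2$.

Each $F\in\cP$ lies in a $\pi$-window for all $\pi$ but one. By \eqref{eq:numbers}, the sum of $w_F[V_\pi]/D_1$ over these $\pi$ is at least
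\[
\frac{D-g-2D/L}{D_1}\,r(F)\ge(L-4)s\,r(F).
\]
Sum \eqref{eq:window} over all $\pi$ and $\Gamma$. Since $(L-4)s/(k-1)-s/k>g$, a sufficiently small $\eps_2$ gives
\begin{equation}\label{eq:lower}
\sum_F\mu(F)\,w_F[X(\mu)]>g\sum_F\mu(F)\,r(F)\qquad\text{for all }\mu\in\|\cP\|.
\end{equation}

\medskip\noindent\emph{The fixed point.}
The map
\[
p\longmapsto\int_0^1\one_{X(\mu_p,\theta)}\,d\theta
\]
sends $P(\C)$ continuously to itself. By Brouwer's theorem it has a fixed point $p$. Then $p=1$ on $X(\mu_p)$, so \eqref{eq:upper} contradicts \eqref{eq:lower}. \qed

\section{Coloring and list coloring}

\begin{proof}[Proof of Theorem~\ref{thm:lists}]
Choose $L\ge6$ and then $q$ so that
\[
\beta=\frac L{L-5}\cdot\frac{k-1}{k-1+\eps}<1,\qquad (1-\beta)q\ge8k^2L^2 .
\]
Put $s=\lceil(k-1+\eps)\Delta/q\rceil$, and choose $\Delta_0$ so that $s\ge s_0$ whenever $\Delta\ge\Delta_0$.

Start with $D=\Delta$. As long as $D\ge4kL^2s$, apply Theorem~\ref{thm:stage} to the uncolored set with $L$ unused groups, and replace $D$ by $D-g$. Since $D$ stays positive, this requires at most $L\Delta/g\le\beta q$ groups. At the end the uncolored set is $4kL^2s$-sparse, and every list has at least $8k^2L^2s$ colors in unused groups. By \eqref{eq:old}, the coloring can be completed.
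\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\Delta=\max(\Delta_0,\max_i\chi(\M_i))$. Give all elements the same list, made of $q$ groups of $\lceil(k-1+\eps)\Delta/q\rceil$ colors each. By Theorem~\ref{thm:lists}, $\chi(\bigcap\EL)\le(k-1+\eps)\Delta+q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lists}]
Take $q$ and $\Delta_0$ from Theorem~\ref{thm:lists} for $\eps/2$, and define $\Delta$ as in the previous proof. Let the lists have size $h\ge(k-1+\eps)\Delta+C'\log(2|V|)$. Put each color in one of $q$ groups, uniformly and independently. By Chernoff's bound, a given list has fewer than $(k-1+\eps/2)\Delta/q$ colors in a given group with probability at most $e^{-ch}$, where $c=c(k,\eps)>0$. For large $C'=C'(k,\eps)$ we have $q|V|e^{-ch}<1$, so some division into groups satisfies the hypothesis of Theorem~\ref{thm:lists}. The contribution of $\Delta_0$ is absorbed in $C$.
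\end{proof}

\end{document}
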